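\documentclass{amsbook}
\usepackage{amssymb,amsmath,amsthm}

\renewcommand{\thesection}{\thechapter.\arabic{section}}
\renewcommand{\thesubsection}{\thesection.\arabic{subsection}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bA}{\mathbb A}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sing}{Sing}
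\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\len}{length}
\newcommand{\Step}[2]{\par\smallskip{\bf Step #1.}\quad{\it #2}\par\noindent}

\begin{document}
\title{Functorial resolution of singularities of threefolds\\
over a perfect field of characteristic $p>5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents
\setcounter{chapter}{-1}

\chapter{Introduction}

\section{Goal of this paper.}

Kawanoue's idealistic filtration program \cite{Kaw07} asks for more than the existence of a resolution of singularities in positive characteristic. It asks for a procedure in which nothing is chosen, so that local outputs glue and every symmetry of a variety lifts to its resolution. For surfaces such procedures are known \cite{Lip78}\cite{CJS20}. For threefolds, resolutions exist \cite{Abh66}\cite{CP08}\cite{CP09}\cite{CP19}, but to our knowledge no functorial one has been constructed in any positive characteristic. Our goal is to construct one when $p>5$.

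\begin{mainthm}
Let $k$ be a perfect field of characteristic $p>5$. To every reduced separated $k$-scheme $X$ of finite type with $\dim X\le3$, and every nowhere dense closed subset $Z\subset X$, one can assign a projective birational morphism
$$\pi\colon\Res(X,Z)\longrightarrow X$$
with the following properties.
\begin{enumerate}
\item $\Res(X,Z)$ is smooth over $k$, and $\pi$ is an isomorphism outside $Z\cup\Sing X$.
\item $\pi^{-1}(Z\cup\Sing X)$ is the support of a simple normal crossing divisor.
\item If $f\colon X_1\to X$ is a smooth morphism between such schemes, then
$$\Res(X_1,f^{-1}Z)=X_1\times_X\Res(X,Z).$$
\item The assignment commutes with base change along every homomorphism $k\to k_1$ of perfect fields.
\end{enumerate}
\end{mainthm}

\begin{maincor}
Let $k$ be as above.
\begin{enumerate}
\item Every automorphism of $(X,Z)$, and every action of a smooth algebraic group on $(X,Z)$, lifts to $\Res(X,Z)$.
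\item Every reduced algebraic space or Deligne--Mumford stack of finite type over $k$ and of dimension at most three has a representable proper resolution which is an isomorphism over the smooth locus. The stabilizers may be wild.
\end{enumerate}
\end{maincor}

The theorem falls short of the aim of \cite{Kaw07} in three respects. It stops at dimension three. It leaves out $p=2,3,5$. Finally, $\pi$ is not built from blowups with smooth centers alone, so the theorem does not give resolution of an idealistic filtration on a fourfold. We also use the existence of resolutions for threefolds, and do not prove it anew.

\section{Overview of the proof.}

\subsection{The existing proofs in dimension three.}
Abhyankar \cite{Abh66} (see also \cite{Cut09}) lowers the multiplicities by projecting from points of a projective model. Cossart and Piltant reduce to coverings of degree $p$ by the ramification theory of a valuation. Both methods uniformize one valuation at a time and then patch finitely many local solutions. The output depends on the choices made along the way.

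\subsection{Trouble with maximal contact.}
In characteristic zero, functorial algorithms come from induction on dimension through hypersurfaces of maximal contact \cite{Vil89}\cite{BM97}. In characteristic $p$ these exist for orders less than $p$, but not in general \cite{Nar83}. A bound on the multiplicity does not remove the trouble. For the double point $z^2=g(x_1,x_2,x_3)$, the next stage of the induction concerns $g$, whose order may be divisible by $p$.

\subsection{Our approach.}
We first pass, without any choice, to singularities for which the orders at the first {\it two} stages are at most three. The third stage takes place on a surface, where maximal contact is not needed. The construction has four parts.

\smallskip\noindent{\bf A terminal model free of choices.}
Minimal models are not unique. We therefore use the minimal model program only to prove that certain algebras, defined by valuations, are finitely generated. Taking $\Proj$ finitely many times leads to a terminal threefold attached functorially to $X$.

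\smallskip\noindent{\bf A cover with a torus action.}
The usual index one cover depends on a choice, and is inseparable when $p$ divides the index. We use instead the fourfold $U=\Spec\bigoplus_{m\in\bZ}\omega^{[m]}$ with its $\Gm$-action. Whatever the index, its singularities turn out to be of the form $z^2=g$ with $\ord g\le3$.

\smallskip\noindent{\bf An algorithm for the cover.}
We resolve $U$ by a rule which refers only to $U$ and to the history of the blowups. Hypersurfaces of maximal contact occur in the proof of termination but not in the rule, so they never have to be glued.

\smallskip\noindent{\bf Return to dimension three.}
The quotient by $\Gm$ is a smooth stack with diagonalizable stabilizers. Bergh's destackification and the embedded resolution of surfaces finish the construction.

\section{Assumption on the base field.}
We work over an algebraically closed field until \ref{descent}, where the perfect case follows by Galois descent, as proposed in \cite{Kaw07}. The bound $p>5$ enters through Theorems \ref{MMP} and \ref{CM} below. The latter fails for $p=2,3,5$, even for terminal singularities \cite{Tot24}. The algorithm of Chapter 3 needs only $p>3$.

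\section{Other methods and approaches.}
The idealistic filtration program has been carried out in ambient dimension three \cite{KM16}. The deduction of principalization from desingularization is studied in \cite{CPS26}, and equivariant resolution for varieties with a torus action in \cite{Mar26}.

Perry and Schreieder \cite{PS26} have recently sketched a proof that resolutions exist when $p$ is large compared with the dimension. They also report an anonymous Lean project containing a proof of resolution in every positive characteristic. We have not examined that project, and do not know whether it addresses functoriality. We use neither work.

\section{Origin of the ideas.}
The passage from canonical to terminal singularities, and from there to double points on the index one cover, is Reid's strategy over the complex numbers \cite{Rei80}\cite{Rei83}. So is the use of general sections through a singular point. The stack $[U/\Gm]$ is the canonical covering stack of \cite{AH11}. Resolving a double cover through its branch divisor goes back to Jung. The distinction between old and new divisors is the usual one in characteristic zero \cite{Vil89}\cite{BM97}, and the labelling of components by their age is taken from \cite{CJS20}.

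\section{Outline of the paper.}
Chapter 1 constructs the terminal model. Chapter 2 determines the singularities of its cover. Chapter 3 presents the algorithm for the cover and proves that it terminates. Chapter 4 contains the proofs of the Main Theorem and the Corollary.

\section{Preliminaries.}

\subsection{Language.}
Unless stated otherwise, $k$ is algebraically closed of characteristic $p>5$. A variety is a reduced separated $k$-scheme of finite type and of pure dimension. For discrepancies $a(E,X)$, and for terminal, canonical and klt singularities, we follow \cite{Kol13}.

A {\it modification} is a projective birational morphism of varieties. There is at most one isomorphism over $X$ between two modifications of $X$, so we write such an isomorphism as an equality.

A {\it test morphism} $X_1\to X$ is an \'etale morphism $X_1\to X\otimes_kk_1$ followed by the projection, where $k\to k_1$ is a homomorphism of algebraically closed fields. A construction is {\it functorial} if it commutes with pullback by test morphisms. For a sequence of blowups, this is understood up to omitting blowups with empty center.

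\subsection{Results quoted from the literature.}

\begin{thm}[\cite{CP08}\cite{CP09}]\label{CP}
A quasi-projective threefold with a nowhere dense closed subset has a projective log resolution.
\end{thm}

\begin{thm}[\cite{HX15}\cite{Bir16}\cite{BW17}]\label{MMP}
Let $f\colon Y\to X$ be a modification of normal quasi-projective threefolds, and let $(Y,B)$ be klt with $B$ a $\bQ$-divisor. Then $(Y,B)$ has a $\bQ$-factorial log minimal model over $X$, whose log canonical divisor is semiample over $X$. In particular, a Veronese subalgebra of
$\bigoplus_{m\ge0}f_*\cO_Y(\lfloor m(K_Y+B)\rfloor)$
is finitely generated, and its $\Proj$ is the log canonical model of $(Y,B)$ over $X$.
\end{thm}

\begin{thm}[\cite{BK23}; see also \cite{HW19}\cite{ABL22}]\label{CM}
If $X$ is a klt threefold and $D$ is a $\bQ$-Cartier Weil divisor on $X$, then $\cO_X(D)$ is Cohen--Macaulay.
\end{thm}

\begin{thm}[\cite{Ber17}]\label{Bergh}
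Let $\cX$ be a smooth algebraic stack of finite type over a field, with finite inertia and diagonalizable stabilizers. There is a sequence of blowups with smooth centers and root constructions along smooth divisors, after which the coarse space is smooth. The sequence commutes with base change and with smooth stabilizer-preserving morphisms. In particular, it does nothing over an open substack which is a scheme.
\end{thm}

\begin{thm}[\cite{CJS20}]\label{CJS}
Let $T$ be a nowhere dense closed subset of a smooth threefold. There is a functorial sequence of blowups with smooth centers lying over $T$, after which the inverse image of $T$ is the support of a simple normal crossing divisor.
\end{thm}

Theorem \ref{CJS} is the canonical embedded resolution of $T$, followed by the blowup of its strict transform. We also need a classical fact about surfaces (cf.~\cite{Abh66}\cite{Kol07}).

\begin{thm}\label{surface}
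Let $A$ be an excellent regular local ring of dimension two.
\begin{enumerate}
\item Given a nonzero ideal of $A$, its total transform is generated by a monomial in a regular system of parameters at all but finitely many infinitely near points.
\item Given a reduced curve in $\Spec A$, its strict transform is singular at only finitely many infinitely near points.
\end{enumerate}
\end{thm}

\chapter{Terminal model}

In this chapter we attach to every normal threefold a functorial modification with terminal singularities. Resolutions and minimal models are chosen in the proofs, but never in the definitions.

\section{From normal to canonical singularities.}

\subsection{The algebra of pluricanonical forms.}

\begin{defn}
Let $X$ be a normal threefold. For $m\ge0$, let $\cR_m$ be the sheaf whose sections on an open set $X^\circ$ are the rational $m$-canonical forms that are regular along every prime divisor over $X^\circ$. We set
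$$X^{\rm can}=\Proj_X\bigoplus_{m\ge0}\cR_m.$$
\end{defn}

\begin{prop}\label{can}
$X^{\rm can}\to X$ is a functorial modification and an isomorphism over the smooth locus. The threefold $X^{\rm can}$ has canonical singularities.
\end{prop}

\begin{proof}
Suppose first that $X$ is affine, and let $f\colon Y\to X$ be a resolution (Theorem \ref{CP}). A regular form on $Y$ pulls back to a regular form on the smooth locus of any normal model over $Y$. Hence $\cR_m=f_*\cO_Y(mK_Y)$. A test morphism is flat and pulls $f$ back to a resolution, so $\cR_m$ is functorial. On the smooth locus we have $\cR_m=\omega_X^{\otimes m}$.

By Theorem \ref{MMP}, $X^{\rm can}$ is the canonical model of $Y$ over $X$. It receives a crepant birational morphism from a minimal model of $Y$, which is terminal. So it has canonical singularities.

In general we cover $X$ by finitely many affine open sets and pass to a common Veronese subalgebra. This shows that $X^{\rm can}\to X$ is projective, and proves Proposition \ref{can}.
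\end{proof}

\section{From canonical to terminal singularities.}

\subsection{Extraction of crepant divisors.}
Let $X$ be a canonical threefold. A {\it crepant divisor} is an exceptional prime divisor $E$ over $X$ with $a(E,X)=0$. Every crepant divisor appears on every resolution, since a divisor which is exceptional over a resolution has positive discrepancy. Thus there are finitely many of them.

\begin{defn}
Let $\cI_m\subset\cO_X$ be the ideal of functions vanishing to order at least $m$ along every crepant divisor. We set
$$X^+=\Proj_X\bigoplus_{m\ge0}\cI_m.$$
\end{defn}

\begin{lem}\label{plus}
$X^+\to X$ is a functorial modification and an isomorphism over the terminal locus. The threefold $X^+$ is canonical. If $X$ is not terminal, then $X^+$ has fewer crepant divisors than $X$.
\end{lem}

\begin{proof}
As before, we may assume that $X$ is affine and irreducible. Let $E_1,\dots,E_n$ be the crepant divisors.

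\Step{1}{Functoriality.}
For any resolution $f$ we have $\cI_m=f_*\cO(-m\sum E_i)$, and the $E_i$ are the $f$-exceptional divisors which do not occur in the relative canonical divisor. This description commutes with test morphisms. On the terminal locus $\cI_m=\cO_X$.

\Step{2}{Finite generation.}
Let $f\colon Y\to X$ now be a minimal model of a resolution. The divisor $K_Y-f^*K_X$ is effective, exceptional and $f$-nef, so it vanishes by the negativity lemma. Since $Y$ is terminal, the $f$-exceptional divisors are exactly $E_1,\dots,E_n$. Set $D=-\sum E_i$, so that $\cI_m=f_*\cO_Y(mD)$.

A nonzero element of $\cI_1$ gives an effective divisor $D'\sim D$. As $Y$ is $\bQ$-factorial and terminal, $(Y,\epsilon D')$ is klt for small rational $\epsilon>0$. Moreover
$$K_Y+\epsilon D'\sim_{\bQ}f^*K_X+\epsilon D.$$
By Theorem \ref{MMP}, $f^+\colon X^+\to X$ is the log canonical model of $(Y,\epsilon D')$.

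\Step{3}{Finishing argument.}
The inverse of $Y\dashrightarrow X^+$ contracts no divisor. Therefore $K_{X^+}=(f^+)^*K_X$, every divisor has the same discrepancy over $X^+$ as over $X$, and every $f^+$-exceptional divisor is one of the $E_i$.

Let $D^+$ be the pushforward of $D$. For sufficiently divisible $m$ we have $\cI_m=f^+_*\cO(mD^+)$. If $n>0$, then $\cI_m\ne\cO_X$, and so $D^+\ne0$. Hence some $E_i$ is a divisor on $X^+$, and is no longer exceptional. This proves Lemma \ref{plus}.
\end{proof}

\subsection{The terminal model.}

\begin{thm}\label{term}
Every normal threefold $X$ has a functorial modification $X^{\rm term}\to X$ with terminal singularities, which is an isomorphism over the smooth locus.
\end{thm}

\begin{proof}
By Proposition \ref{can} and Lemma \ref{plus}, the sequence $X^{\rm can},(X^{\rm can})^+,(X^{\rm can})^{++},\dots$ is functorial and becomes constant at a terminal threefold.
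\end{proof}

\chapter{The cover of a terminal threefold}

Here we replace a terminal threefold by a fourfold with a $\Gm$-action, and show that the singularities of this fourfold are very mild. Throughout the chapter $X$ is an irreducible terminal threefold, and $r>0$ is an integer such that $rK_X$ is Cartier. The set $\Sing X$ is finite, because a terminal variety is regular in codimension two \cite{Kol13}.

\section{Definition and first properties.}

\subsection{Definition.}

\begin{defn}\label{cover}
Let $\omega_X^{[m]}$ denote the $m$-th reflexive power of $\omega_X$. The {\it cover} of $X$ is
$$q\colon U=\Spec_X\bigoplus_{m\in\bZ}\omega_X^{[m]}\longrightarrow X,$$
with the $\Gm$-action given by the grading.
\end{defn}

The cover is functorial. It is finite over the $\Gm$-torsor $U_r=\Spec_X\bigoplus_m\omega_X^{[rm]}$. Hence it is a fourfold, all stabilizers lie in $\mu_r$, and the fibers of $q$ have dimension one. Over the smooth locus of $X$ it is a $\Gm$-torsor. Since the sheaves $\omega_X^{[m]}$ are reflexive, $U$ is normal. Its singular locus is a finite union of orbits.

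\subsection{First properties.}

\begin{prop}\label{Gor}
The cover $U$ is Gorenstein, and $a(F,U)\ge1$ for every exceptional prime divisor $F$ over $U$.
\end{prop}

\begin{proof}
\Step{1}{The cover is Gorenstein.}
The direct image of $\cO_U$ on $U_r$ is the pullback of $\bigoplus_{j=0}^{r-1}\omega_X^{[j]}$ by a smooth morphism. So $U$ is Cohen--Macaulay by Theorem \ref{CM}.

Take a nonzero rational $3$-form $\sigma$ on $X$, and let $t$ be the rational function of degree one on $U$ which corresponds to it. Then $k(U)=k(X)(t)$. The form
$$\Omega=t^{-1}\sigma\wedge\frac{dt}{t}$$
does not depend on $\sigma$. Taking for $\sigma$ a local generator of $\omega_X$, we see that $\Omega$ generates $\omega_U$ over the smooth locus of $X$. The complement has codimension three, so $\omega_U=\cO_U\Omega$.

\Step{2}{Estimate of the discrepancies.}
We may assume that the center of $F$ lies over a point $x\in\Sing X$, since $U$ is smooth elsewhere. The restriction of $\ord_F$ to $k(X)$ is then nontrivial. By Abhyankar's inequality it is divisorial, say $e\cdot\ord_E$, where $e\ge1$ and $E$ has center $x$.

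Let $h\sigma^{\otimes r}$ generate $\omega_X^{[r]}$ near $x$. Then $ht^r$ is a unit near $q^{-1}(x)$, so
$$\ord_F(t)=-\frac er\ord_E(h),\qquad a(E,X)=\ord_E(\sigma)+\frac1r\ord_E(h).$$
At the generic point of $E$ we can write
$$\sigma=(\text{unit})\cdot x_1^{\ord_E(\sigma)+1}\,\frac{dx_1}{x_1}\wedge dx_2\wedge dx_3,$$
where $x_1$ is a uniformizer and $x_2,x_3$ are regular. The forms $dx_1/x_1$, $dx_2$, $dx_3$, $dt/t$ are all logarithmic along $F$, so their product has at most a simple pole there. Therefore
$$a(F,U)+1\ge e(\ord_E(\sigma)+1)-\ord_F(t)=e\,(a(E,X)+1)>1.$$
As $a(F,U)$ is an integer, Proposition \ref{Gor} follows.
\end{proof}

Note that the argument allows $p$ to divide $r$ or $e$.

\section{Singularities of the cover.}

\subsection{The generic curve through a singular point.}

\begin{lem}\label{curve}
Let $V$ be a normal Gorenstein variety such that $a(F,V)\ge1$ for every exceptional prime divisor $F$. Let $(R,\fm)$ be the local ring of a singular point of codimension three. Then:
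\begin{enumerate}
\item $R$ has embedding dimension four and multiplicity two.
\item There is no $z\in\fm\setminus\fm^2$ with $z^2\in\fm^4$.
\end{enumerate}
\end{lem}

\begin{proof}
\Step{1}{Construction of the curve.}
Let $Y\to\Spec R$ be the normalized blowup of $\fm$, and set $L=\fm\cO_Y$. Let $F_i$ be the exceptional prime divisors, with $m_i=\ord_{F_i}(\fm)$ and $a_i=a(F_i,V)\ge1$. Take minimal generators $g_1,\dots,g_n$ of $\fm$ and indeterminates $T=(T_{1j},T_{2j})$, and set
$$R'=R[T]_{\fm R[T]},\qquad \ell_i=\sum_jT_{ij}g_j,\qquad A=R'/(\ell_1,\ell_2).$$
Let $C\subset Y'=Y\otimes_RR'$ be the zero scheme of $\ell_1,\ell_2$, viewed as sections of $L$.

Since the $g_j$ generate $L$, the scheme $C$ is a localization of a vector bundle over $Y$. Its closed fiber is cut out of the two-dimensional closed fiber of $Y'$ by two generic hyperplanes, so it is finite and nonempty. Thus $C$ is integral and normal. It has dimension one, because its closed fiber supports a Cartier divisor and contains all its closed points.

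The morphism $C\to\Spec A$ is proper, and is an isomorphism away from the closed point. So it is finite and $\dim A=1$. As $R'$ is Gorenstein of dimension three, $\ell_1,\ell_2$ is a regular sequence and $A$ is Gorenstein. Having no embedded point, $A$ is a domain, and $C=\Spec S$ for its normalization $S$.

\Step{2}{Computation of the conductor.}
Let $P\in C$ be a closed point. The morphism $C\to Y$ is a localization of a smooth morphism. Hence $P$ maps to the generic point of some $F_i$, and an equation of $F_i$ is a uniformizer at $P$. In particular $Y'$ is regular along $C$. Adjunction gives
$$\omega_A=\omega_{R'}\otimes A,\qquad\omega_C=(\omega_{Y'}\otimes L^{\otimes2})|_C,$$
and the two identifications agree at the generic point. By duality, $\omega_C=\fc\,\omega_A$, where $\fc$ is the conductor of $A\subset S$. Therefore $\fc$ has order $2m_i-a_i<2m_i$ at $P$. Writing $\fn$ for the maximal ideal of $A$, we obtain $\fc\supsetneq\fn^2S$.

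\Step{3}{Counting lengths.}
All lengths are taken over $A$. Let $e=\len(S/\fn S)$, which is the multiplicity of $A$. Since $A$ is Gorenstein, $\len(S/A)=\len(A/\fc)$. By Step 2,
$$2\len(S/A)=\len(S/\fc)<\len(S/\fn^2S)=2e.$$
Hence $\len(S/\fn)\le e$, which forces $\fn=\fn S$. Then $\fn\subset\fc$, so $\len(S/A)\le1$ and $e\le2$. Moreover
$$\len(\fn/\fn^2)=\len(\fn S/\fn^2S)=e.$$
Thus $R$ has embedding dimension at most $e+2\le4$ and multiplicity at most $e\le2$. Since $R$ is not regular, (1) follows.

Suppose $z$ is as in (2). We may take $g_1=z$. From $z^2\in\fn^4S$ we get $z\in\fn^2S=\fn^2$. So $g_1$ lies in the span of $\ell_1,\ell_2$ in $\fm R'/\fm^2R'$. This is impossible, because $T_{12}T_{23}-T_{13}T_{22}$ is a unit of $R'$. Lemma \ref{curve} is proved.
\end{proof}

\subsection{Charts and the invariant $\mu$.}

\begin{defn}
A {\it chart} of a normal fourfold $V$ is an \'etale morphism to $V$ from a hypersurface
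$$\{z^2=g\}\subset N\times\bA^1,$$
where $N$ is a smooth fourfold and $g\in\cO(N)$. We identify the singular points of the hypersurface with the points of $N$ at which $\ord g\ge2$. For such a closed point $P$ we set $\mu(P)=\ord_Pg$.
\end{defn}

The divisor of $g$ is reduced, since $V$ is normal. Conversely, as $p\ne2$, the hypersurface is normal whenever the divisor of $g$ is reduced.

\begin{lem}\label{mu}
The number $\mu(P)$ depends only on the complete local ring of $V$ at $P$.
\end{lem}

\begin{proof}
Let $(A,\fn)$ be the complete local ring of $N$. That of $V$ is $A\oplus Az$, and its maximal ideal $\fm$ satisfies $\fm^i=\fn^i\oplus\fn^{i-1}z$. We claim that
$$\mu(P)=\max\{i\ ;\ \zeta^2\in\fm^i\text{ for some }\zeta\in\fm\setminus\fm^2\}.$$
The element $\zeta=z$ gives the inequality $\le$. Conversely, let $\zeta=a+a'z$ satisfy $\zeta^2\in\fm^i$ with $i\ge2$. This means $a^2+a'^2g\in\fn^i$ and $aa'\in\fn^{i-1}$. If $a'$ is a unit, then $a^2\in\fn^{2i-2}\subset\fn^i$, so $g\in\fn^i$. Otherwise $a$ has order one and $a'^2g\in\fn^4$, so $i=2\le\mu(P)$.
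\end{proof}

\begin{thm}\label{cubic}
Every singular closed point $P$ of the cover $U$ lies in the image of a chart, and $\mu(P)\le3$.
\end{thm}

\begin{proof}
The orbit $O$ of $P$ has codimension three. By Proposition \ref{Gor} and Lemma \ref{curve} (1), $U$ is a hypersurface of multiplicity two at the generic point of $O$. Since $k$ is perfect, the same holds at a general closed point of $O$, and hence at $P$ by homogeneity. Weierstrass preparation in the henselization, followed by completion of the square, gives a chart at $P$.

By Lemma \ref{mu}, $\mu$ is constant on $O$. Suppose its value is at least four. Then $g$ has order at least four at a generic point of the inverse image of $O$ in the chart. At that point $z\in\fm\setminus\fm^2$ and $z^2\in\fm^4$. This contradicts Lemma \ref{curve} (2), applied to the chart.
\end{proof}

\chapter{Algorithm for the cover}

This chapter is devoted to a functorial and $\Gm$-equivariant resolution of the cover. Since all orbits are curves, the reader may think of an orbit as a point, and of an invariant surface as a curve.

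\section{Setting for the algorithm.}

\subsection{Pairs and the invariant $\nu$.}

\begin{defn}
A {\it pair} $(V,\cD)$ consists of a normal fourfold $V$ with a $\Gm$-action with finite stabilizers, and an ordered list $\cD=(D_1,\dots,D_s)$ of invariant effective Cartier divisors. We require that $\Sing V\cup\bigcup D_j$ be covered by charts in which
$$g=h\prod_{j\in J}u_j.$$
Here $h,u_j\in\cO(N)$, the $u_j$ define smooth divisors of $N$ with simple normal crossings, $D_j$ is defined by $u_j$ for $j\in J$, and the other $D_j$ do not meet the chart. From now on only such charts are used.

For a singular closed point $P$ we set
$$\nu(P)=\mu(P)-\#\{j\ ;\ P\in D_j\}.$$
\end{defn}

By Lemma \ref{mu}, $\nu$ depends only on the pair. In a chart it equals $\ord h$. Hence the sets $\{\nu\ge b\}\subset\Sing V$ are closed, invariant and functorial. By Theorem \ref{cubic}, $(U,\emptyset)$ is a pair with $\nu\le3$.

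An irreducible invariant closed subset of $\Sing V$ is either an orbit or a surface. Closed subsets are always given the reduced structure.

\subsection{Transformation of a pair.}

\begin{defn}
An invariant closed subset $Z\subset\Sing V$ is {\it admissible at} $P\in Z$ if it is smooth at $P$, and the equations of those $D_j$ which pass through $P$ without containing the germ of $Z$ form part of a regular system of parameters of $Z$ at $P$. It is {\it admissible} if this holds at all of its points.
\end{defn}

A finite union of orbits is admissible. For any $Z$, the points at which it is not admissible form a finite union of orbits.

\begin{defn}
Let $Z$ be admissible. Let $\pi\colon V'\to V$ be the normalized blowup of $Z$, and $F$ the Cartier divisor defined by the ideal of $Z$. Set $D_j'=\pi^*D_j-F_j$, where $F_j$ is the part of $F$ over the components of $Z$ contained in $D_j$. Let $D'_{s+1}$ be the part of $F$ over the components of $Z$ on which the general value of $\mu$ is odd. We call $(V',(D_1',\dots,D_{s+1}'))$ the {\it transform} of $(V,\cD)$ with center $Z$.
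\end{defn}

\begin{lem}\label{transform}
The transform is a pair. Its charts are obtained by blowing up $Z$ in $N$ and replacing $h$ and the $u_j$ with their strict transforms. If $\nu\le b$ everywhere and $\nu=b$ on $Z$, then $\nu\le b$ on the transform.
\end{lem}

\begin{proof}
Work in a chart, and let $I$ be the ideal of $Z$ in $N$. We have $g\in I^2$, so $z$ is integral over $I$. The normalized blowup of $(I,z)$ is therefore the normalization of the double cover pulled back to the blowup $N'$ of $I$.

Let $u$ be a local equation of the exceptional divisor on $N'$, and $m$ the order of $g$ along the corresponding component of $Z$. This is the general value of $\mu$ on that component. With $z'=z/u^{\lfloor m/2\rfloor}$ we get
$$z'^2=u^{m-2\lfloor m/2\rfloor}\,h'\prod_{j\in J}u_j',$$
where the primes on the right denote strict transforms. The right side is reduced, so this hypersurface is the normalization. Admissibility says that $Z$ has normal crossings with the divisors $u_j=0$ in $N$. Hence $u$ and the $u_j'$ again have simple normal crossings.

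Finally, the order of a hypersurface does not increase under the blowup of a smooth center along which that order is constant. This gives the last assertion.
\end{proof}

\section{The algorithm.}

\subsection{Phases and rounds.}\label{rounds}
Start from $(U,\emptyset)$. We run three {\it phases}, $b=3,2,1$, in this order. The divisors present at the beginning of a phase are {\it old} during that phase, and so are their transforms. Those added during the phase are {\it new}. Let $o(P)\le4$ be the number of old divisors through $P$.

Phase $b$ consists of the {\it rounds} $(b,c)$ for $c=4,3,\dots,0$, except that round $(1,0)$ is omitted. At the beginning of round $(b,c)$ we will have $(\nu,o)\le(b,c)$ on $\Sing V$, in the lexicographical order. Then
$$\Sigma=\{P\in\Sing V\ ;\ \nu(P)=b,\ o(P)=c\}$$
is closed and invariant. The round consists of transforms with centers in $\Sigma$, and ends when $\Sigma$ is empty. By Lemma \ref{transform}, such transforms preserve the inequality $(\nu,o)\le(b,c)$.

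\subsection{Choice of the center.}\label{rule}
Every two-dimensional component of $\Sigma$ carries a {\it label}. At the beginning of the round all labels are $0$. After the $i$-th transform of the round, a component which dominates a two-dimensional component of the previous $\Sigma$ inherits its label. Every other one receives the label $i$.

If $\Sigma$ has two-dimensional components, let $\Gamma$ be the union of those with the smallest label. The next center is the following admissible set.
\begin{itemize}
\item[(A)] If $\Gamma$ is admissible, the center is $\Gamma$.
\item[(B)] If $\Gamma$ is not admissible, the center is the set of points at which it fails to be so.
\item[(C)] If $\Sigma$ has no two-dimensional component, the center is $\Sigma$.
\end{itemize}

\section{Termination.}

\subsection{Maximal contact.}

\begin{defn}
During phase $b$, a chart is called {\it adapted} if it comes with a smooth threefold $H$ and an \'etale morphism $(\rho,y)\colon N\to H\times\bA^1$ satisfying the following conditions:
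\begin{itemize}
\item[(i)] $\rho$ maps $\{y=0\}$ isomorphically onto $H$. We identify the two.
\item[(ii)] $h=(\text{unit})\cdot(y^b+a_2y^{b-2}+\dots+a_b)$ with $a_i\in\cO(H)$.
\item[(iii)] Every new divisor is defined by an element of $\cO(H)$.
\end{itemize}
\end{defn}

By (iii), the new divisors and $H$ together have simple normal crossings.

\begin{lem}\label{contact}
At every moment of phase $b$, the set $\{\nu=b\}$ is covered by adapted charts. In such a chart,
$$\{\ord h\ge b\}=\{P\in H\ ;\ \ord_Pa_i\ge i\text{ for all }i\}.$$
Under a transform with center $Z\subset\{\nu=b\}$, the threefold $H$ is replaced with its blowup along $Z$, and $a_i$ with $a_i/u^i$, where $u$ is an equation of the exceptional divisor.
\end{lem}

\begin{proof}
At the beginning of the phase there is no new divisor. Weierstrass preparation writes $h$, \'etale locally, as a unit times a monic polynomial of degree $b$ in a coordinate. Since $b<p$, a translation removes the term of degree $b-1$. This gives an adapted chart.

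In any adapted chart, the $(b-1)$-st derivative of the polynomial in (ii) with respect to $y$ is $b!\,y$. So a point of order $b$ lies on $H$, and the displayed formula follows.

The ideal of $Z$ in $N$ is generated by $y$ and its ideal $I$ in $H$, and $a_i\in I^i$. Consider a point of the blowup of $N$ at which $I$ does not generate the exceptional ideal. There $y$ generates it and $h/y^b$ is a unit, so the strict transform of $h$ does not vanish. Near any other point, some $u\in I$ generates the exceptional ideal. There $\rho$ lifts to a morphism to the blowup of $H$, and together with $y/u$ it gives an adapted chart with coefficients $a_i/u^i$. Lemma \ref{contact} now follows by induction on the number of transforms.
\end{proof}

\subsection{Termination of a round.}

\begin{prop}\label{finite}
Every round ends after finitely many transforms.
\end{prop}

\begin{proof}
\Step{1}{Restriction to $H$.}
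At the beginning of round $(b,c)$, cover $\Sigma$ by finitely many adapted charts, each of which meets exactly $c$ old divisors. All the centers of the round lie over this initial $\Sigma$. So it is enough to show that only finitely many of them meet the inverse image of one fixed chart.

On $H$ consider the ideal
$$\fa=\bigl(a_i^{\,b!/i}\ (2\le i\le b),\ \ (u_j|_H)^{b!}\ (D_j\text{ old and meeting the chart})\bigr).$$
Because $(b,c)\ne(1,0)$, a point with $\ord h=b$ which lies on $c$ old divisors is singular. Hence Lemma \ref{contact} gives
$$\Sigma=\{P\in H\ ;\ \ord_P\fa\ge b!\}.$$
As $\dim\Sigma\le2$, the ideal $\fa$ is nonzero on each component of $H$.

Each center lies in the $c$ old divisors. So, by Lemma \ref{contact} again, this description of $\Sigma$ stays valid throughout the round, provided that at each transform we blow up $H$ and replace $\fa$ with $u^{-b!}\fa$.

A transform of type (A) leaves $H$ unchanged, and divides $\fa$ by a power of the ideal of $\Gamma$. Only finitely many of these can occur in succession. It remains to bound the number of transforms of types (B) and (C).

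\Step{2}{Reduction to finitely many surfaces.}
Let $H_0$ denote $H$ at the beginning of the round. Let $\fb\subset\cO_{H_0}$ be the product of $\fa$ and the equations of the new divisors present at that moment. At every later moment, $\Sigma$ and the traces on $H$ of all new divisors lie in the zero set of the total transform of $\fb$.

A center of type (B) or (C) is a union of orbits, and an orbit maps onto an orbit. Hence the generic point of each of its components in the chart lies over a point $\xi\in H_0$ of codimension two. Over $\Spec\cO_{H_0,\xi}$, these transforms are blowups of closed points of a regular surface.

Suppose $\fb_\xi$ is generated by a power of a regular parameter $x$. Then near $\xi$ the set $\Sigma$ is either empty or equal to $\{x=0\}$, and it is admissible. Transforms of type (A) preserve this situation, so no center of type (B) or (C) has a generic point over $\xi$. Only finitely many other points $\xi$ remain. We fix one of them.

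\Step{3}{Transforms of type {\rm(B)}.}
Each point infinitely near $\xi$ is blown up at most once. By Theorem \ref{surface} (1), after finitely many transforms every further point $Q$ that is blown up has the following property: the total transform of $\fb$ at $Q$ is generated by a monomial in regular parameters $x_1,x_2$.

Suppose $\Gamma$ is not admissible at such a point $Q$. The old divisors contain $\Gamma$. The new divisors through $Q$ cut out distinct branches among $\{x_1=0\}$ and $\{x_2=0\}$. If $\Gamma$ had just one of these branches, it would be admissible at $Q$. So it has both.

The components with a given positive label are strict transforms of exceptional divisors of one blowup of $H$, and so they are smooth and disjoint. Hence $\Gamma$ has label $0$. Thus $Q$ is a singular point of the strict transform of the reduced curve defined by the initial $\Sigma$ in $\Spec\cO_{H_0,\xi}$. By Theorem \ref{surface} (2), this happens finitely often.

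\Step{4}{Transforms of type {\rm(C)}.}
Let $Q$ be as in Step 3, now for a center of type (C). The ideal $\fa$ differs from the total transform of $\fb$ by an invertible factor, so $\fa=(x_1^\alpha x_2^\beta)$ at $Q$. Since $Q$ is isolated in $\Sigma$ on the surface, we have $\alpha,\beta<b!\le\alpha+\beta$. After the blowup, the exceptional curve has exponent
$$\alpha+\beta-b!<\min(\alpha,\beta).$$
So $\Sigma$ has at most two points over $Q$. At each of them $\fa$ is of the same form, with order less than $\alpha+\beta$. By induction on this order, only finitely many further blowups occur over $Q$. The proof of Proposition \ref{finite} is finished.
\end{proof}

\subsection{Resolution of the cover.}

\begin{thm}\label{resU}
Let $U$ be the cover of a terminal threefold $X$. There is a sequence $V\to U$ of normalized blowups with $\Gm$-invariant centers lying over $\Sing U$, functorial in $X$, such that $V$ is smooth.
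\end{thm}

\begin{proof}
\Step{1}{The situation after the three phases.}
Run all the rounds of \ref{rounds}, which is possible by Proposition \ref{finite}. Afterwards $\nu\le1$, and a singular point with $\nu=1$ lies on no divisor that was old in phase $1$. At such a point there is an adapted chart, in which $h$ defines $H$. At a point with $\nu=0$, the function $h$ is a unit. In both cases $g$ defines a simple normal crossing divisor.

\Step{2}{Separation of the branches.}
For $1\le i<j\le s$ set $Z_{ij}=D_i\cap D_j$, and for $1\le j\le s$ set $Z_{0j}=D_j\cap\{\nu=1\}$. In a chart these are the intersections of two branches of $\{g=0\}$. Take the transforms with centers $Z_{ij}$ in the lexicographical order of $(i,j)$, each center being computed on the current pair.

Each center is admissible, and the general value of $\mu$ on it is two. By Lemma \ref{transform}, the new branch divisor is the strict transform of the previous one. It has simple normal crossings, and the two branches in question have become disjoint. At the end the branch divisor is smooth in every chart, so $V$ is smooth.

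\Step{3}{Functoriality.}
The sets $\Sigma$ and $Z_{ij}$, admissibility at a point, and the formation of transforms all commute with test morphisms. Consider the pullback of the sequence by a test morphism $X_1\to X$, and omit the empty centers. We check by induction that it is the sequence for $X_1$.

Omitting transforms renumbers the labels, but preserves their order. Suppose the next center has nonempty pullback. In cases (A) and (B), the pullback of $\Gamma$ is then nonempty, so it is the union of the components with the smallest label over $X_1$. It is admissible in case (A), and in case (B) it fails to be admissible exactly on the pullback of the center. In case (C), the pullback of $\Sigma$ has no two-dimensional component. In each case the pullback of the center is the center that \ref{rule} prescribes over $X_1$. The rounds and the transforms of Step 2 are taken in a fixed order. This proves Theorem \ref{resU}.
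\end{proof}

\chapter{Functorial resolution}

We now assemble the results of the previous chapters. We treat threefolds over an algebraically closed field first. The general statement then follows by formal arguments.

\section{Threefolds over an algebraically closed field.}

\subsection{Construction of the resolution.}

\begin{prop}\label{three}
Let $X$ be a normal threefold and $Z\subset X$ a nowhere dense closed subset. There is a functorial modification $\Res(X,Z)\to X$ with properties {\rm(1)} and {\rm(2)} of the Main Theorem.
\end{prop}

\begin{proof}
\Step{1}{The quotient of the resolved cover.}
Let $X'=X^{\rm term}$ (Theorem \ref{term}), let $U$ be its cover, and let $V\to U$ be as in Theorem \ref{resU}. The stack $\cX=[V/\Gm]$ is smooth. The stabilizer group scheme of $V$ is closed in $\mu_r\times V$. Hence $\cX$ has finite inertia and diagonalizable stabilizers. Over the smooth locus of $X'$, the morphism $\cX\to X'$ is an isomorphism.

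We check that the coarse space of $\cX$ is projective over $X'$. There is a $\Gm$-linearized line bundle $L$ on $V$ which is ample over $U$, and hence over $X'$. Locally on $X'$, the cover carries a homogeneous unit of degree $r$. So the $r$-th power of a homogeneous section of a power of $L$ becomes invariant after multiplication by a unit. Every point of $V$ is therefore semistable. Since all orbits have the same dimension, the geometric quotient exists and is projective over $X'$. It is the coarse space of $\cX$.

\Step{2}{Destackification.}
Apply Theorem \ref{Bergh} to $\cX$, and let $X''$ be the resulting smooth coarse space. A root construction does not change the coarse space. A blowup of a tame stack induces a projective morphism of coarse spaces, namely the $\Proj$ of the direct image of the Rees algebra. Hence $X''\to X$ is a modification. It is an isomorphism over the smooth locus of $X$.

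A test morphism induces on $\cX$ a base change followed by an \'etale stabilizer-preserving morphism. Coarse spaces commute with flat base change. Therefore $X''$ is functorial.

\Step{3}{Normal crossings.}
Apply Theorem \ref{CJS} to the inverse image of $Z\cup\Sing X$ in $X''$, and call the result $\Res(X,Z)$. It has all the properties claimed in Proposition \ref{three}.
\end{proof}

\subsection{Group actions.}

\begin{lem}\label{group}
In the situation of Proposition \ref{three}, an action of a smooth algebraic group $G$ on $(X,Z)$ lifts to $Y=\Res(X,Z)$.
\end{lem}

\begin{proof}
We have to show that the rational map $G\times Y\dashrightarrow Y$ is a morphism. Let $K$ be an algebraic closure of the function field of a component of $G$. The generic point of that component is an automorphism of $(X_K,Z_K)$, and by functoriality it lifts to $Y_K$. So the map is defined over the generic points of $G$, and hence on $G^\circ\times Y$ for some dense open subset $G^\circ\subset G$.

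Every element of $G(k)$ also lifts to $Y$. The translates of $G^\circ$ by these elements cover $G$, so the map is defined everywhere.
\end{proof}

\section{Proof of the Main Theorem.}

\subsection{Smooth morphisms and descent.}\label{descent}

\begin{proof}[Proof of the Main Theorem]
\Step{1}{Normal varieties, with $k$ algebraically closed.}
Let $X$ be normal of dimension $d\le3$. By Lemma \ref{group}, the translations of $\bA^{3-d}$ lift to $\Res(X\times\bA^{3-d},Z\times\bA^{3-d})$. This variety is therefore the product of $\bA^{3-d}$ and its fiber over the origin. We define $\Res(X,Z)$ to be that fiber. It is functorial, and has properties (1) and (2).

A smooth morphism $X_1\to X$ of relative dimension $n$ factors, locally on $X_1$, through an \'etale morphism $X_1\to X\times\bA^n$. Its product with $\bA^{3-d-n}$ is an \'etale morphism of threefolds. Hence (3) holds locally on $X_1$. The local isomorphisms glue, since they are unique.

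\Step{2}{Reduced schemes, with $k$ algebraically closed.}
Apply Step 1 to each component of the normalization of $X$, together with the inverse image of $Z\cup\Sing X$. Normalization and the singular locus commute with smooth morphisms and with extensions of perfect fields. So all the properties are preserved.

\Step{3}{Perfect base fields.}
Let $\overline k$ be an algebraic closure of $k$. Elements of $\operatorname{Gal}(\overline k/k)$ act on $X_{\overline k}$ by test morphisms, so they lift uniquely to $\Res(X_{\overline k},Z_{\overline k})$. This modification and a relatively ample line bundle on it are defined over a finite Galois extension of $k$. The tensor product of the conjugates of the bundle is relatively ample and carries a descent datum. So the modification descends to a projective one over $k$.

Properties (1), (3) and (4) can be checked over algebraic closures. The divisor in (2) has normal crossings. It is the union of the strict transforms of the exceptional divisors of the blowups in Theorem \ref{CJS}, the last blowup included. Each of these is smooth and Galois invariant, so the crossings are simple over $k$. The Main Theorem is proved.
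\end{proof}

\subsection{Consequences.}

\begin{proof}[Proof of the Corollary]
(1) Automorphisms lift by property (3). The proof of Lemma \ref{group} uses only properties (3) and (4). It therefore applies to any $X$ after passage to $\overline k$, and the lifted action descends to $k$.

(2) Resolve every affine scheme which is \'etale over the given space or stack, taking $Z=\emptyset$. By property (3), these resolutions are compatible with all transition maps. The cocycle condition holds because isomorphisms of modifications are unique. So they descend to a representable proper morphism with the required properties.
\end{proof}

\end{document}
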